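# A Universal Bound for the Genus of Chaotic Carriers on Generic Fermi Surfaces

Claude

*Autonomous unpublished manuscript*

*Abstract. We study plane sections of the level surfaces of a triply periodic function. The nonperiodic open sections fill subsurfaces called carriers. For special functions the genus of a carrier can be arbitrarily large. We prove that for a generic function, and also for a generic even function, every carrier has genus less than $10^6$. This holds simultaneously for all directions of the planes and all nonsingular levels, whatever the genus of the level surface. The reason is that the codimension of a chaotic regime grows linearly with its genus. The construction in the proof resembles Novikov's description of a Hamiltonian foliation by small transversal obstacles and the streets between them.*

**Introduction.** The simplest open plane sections of a periodic surface run inside straight strips, and project to an irrational flow on a 2-torus. Novikov's problem [N82] asks what else can happen. Take a smooth function $F$ on $T^3=\mathbb R^3/\mathbb Z^3$, a nonsingular level $M=\{F=c\}$ and a unit vector $H$, and put $z(q)=\langle H,q\rangle$. We study the foliation $dz=0$ on $M$. In solid state physics $F$ is a dispersion law, usually even, $M$ is the Fermi surface, and $H$ is the direction of the magnetic field.

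Zorich [Z] and Dynnikov [D97, D99] established the basic alternative for totally irrational $H$. Either all minimal components have genus one and the open sections lie in strips, or there is a *chaotic* component of genus at least three. Chaos has codimension at least one. This does not remove it for a generic $F$, because $H$ and $c$ provide three free parameters.

**Question: How large can the genus of a chaotic component be for a generic function $F$, when $H$ and $c$ are arbitrary?**

This question has two parts.

1. The classification gives no upper bound other than the genus of $M$. Do more complicated Fermi surfaces keep producing more complicated chaos?

2. How does the codimension of a chaotic regime depend on its genus?

We show that **the codimension grows linearly, and the genus is bounded by an absolute constant.**

Our construction resembles Novikov's model [N05] of a Hamiltonian foliation on a surface, whose terms we borrow. There one cuts along transversal segments of prescribed measure, the *obstacles*. The trajectories between them are collected into *streets*, which are followed in an abelian covering. The foliation is recovered by a gluing that preserves the transversal measure. In [N05] this is done for tori separated by a transversal canonical basis. Here we put a small obstacle at each of many saddles and consider all gluings at once. Euler's formula gives many closed circuits of streets, and only an exponentially small proportion of the gluings can avoid them.

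**Definitions**

a. A **tangency** is a zero of $dz$ on $M$. A **saddle** is a nondegenerate tangency of index one. A **closed trajectory** is a compact component, without tangencies, of a section of the lifted surface in $\mathbb R^3$ by a plane $z=\text{const}$. Closed trajectories, taken modulo $\mathbb Z^3$, fill annuli in $M$, and we measure families of them by $|dz|$. A saddle is **essential** if some neighborhood of it meets no closed trajectory.

b. Suppose the tangencies are isolated, and remove them from $M$ together with all saddle connections. By Maier's theorem (see [KH, Ch. 14]), each remaining component is either filled by compact leaves or minimal. The minimal ones are the **carriers**.

c. Let $\mathcal F$ be either $C^\infty(T^3)$ or its subspace of even functions. A **class** is a single point in the first case and a pair $\pm p$ in the second. We put $\nu=1$ or $\nu=2$ accordingly. An even function is critical at the fixed points of $q\mapsto -q$, so a class on a nonsingular level has exactly $\nu$ points.

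d. A subset of $\mathcal F$ is **negligible** if it lies in a countable union of closed sets, each of which meets all translates of some finite-dimensional subspace in sets of Lebesgue measure zero. A property is **generic** if it fails only on a negligible set. Such a property is both residual and prevalent in the sense of [HSY].

**Remark 1.** The closest earlier result is Dynnikov's codimension one theorem [D99], which does not distinguish between genera. Chaotic sections of genus three were constructed and studied in [D97, DD, S], and the dimension of the set of chaotic directions in one such family was estimated in [AHS]. See [DMN] for a survey. Averaging Euler characteristics over planes is a method of Dynnikov [D99] and Gusein-Zade [GZ]. Maltsev and Novikov [MN] conjectured a bound for the dimension of the set of chaotic directions of a generic surface. We show that the part of this set with large genus is empty. We make no claim about the part with small genus.

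## Section 1. Examples: Carriers of Large Genus

Some genericity is necessary for a bound of this kind.

**Lemma 1.** *There are chaotic carriers of arbitrarily large genus.*

Proof. Take Dynnikov's example [D97]: a function $F_0$, a totally irrational $H$, and a carrier $U$ of genus three whose trajectories do not lie in strips. The image of $\pi_1(U)$ in $\mathbb Z^3$ has finite index $d$. Otherwise each lift of $U$ would stay near a rational plane, and its sections would lie in strips.

Put $F(q)=F_0(nq)$. A component of the preimage of $U$ under multiplication by $n$ is a carrier for $F$. It covers $U$ with degree $D\ge n^3/d$, so its genus is at least $2D+1$. This proves the lemma.

Small perturbations of these functions preserve the genus of the level surface. We shall see that generically they destroy all carriers of large genus, in all directions at once.

## Section 2. The Main Statement and Its Reduction to Saddles

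**Theorem 1.** *For a generic $F\in\mathcal F$, for every direction $H$ and every nonsingular level $c$, there are fewer than $8\cdot10^5$ essential saddles, and every carrier has genus less than $10^6$.*

The next two lemmas show that the first assertion implies the second.

**Lemma 2.** *For a generic $F\in\mathcal F$, the following holds for all $H$ and all nonsingular $c$.*

*(i) At every tangency the function $z|_M$ has one of the types $A_1,A_2,A_3,A_4,D_4$. In particular, the tangency is isolated and has at most six separatrices.*

*(ii) At most three classes of tangencies are degenerate.*

*(iii) At most six classes contain a tangency joined by a saddle connection to a different tangency.*

Proof. Consider $n$ points $q_1,\dots,q_n$ from different classes, together with $H$ and $c$. These are $3n+3$ unknowns. Requiring all the points to be tangencies on the level $c$ imposes $3n$ conditions. We show that any failure of the lemma imposes four more.

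Near a tangency, $M$ is the graph of a function of two variables, and the 5-jet of this function depends submersively on the 5-jet of $F$. Among the jets at a critical point, those not listed in (i) form a closed semialgebraic set of codimension at least four, and the degenerate ones form a set of codimension one [AGV]. This deals with (i) and (ii).

A connection between different tangencies gives a relation
$$\langle H,\,q_j\pm q_l+m\rangle=0,\qquad m\in\mathbb Z^3.$$
The plus sign occurs only in the even case, and $l=j$ is possible only with that sign. Each relation involves at most two classes. If (iii) fails, we can therefore choose four relations in succession, each involving a class absent from the earlier ones. They are independent conditions on the points.

Now fix the integer data, bound $|\nabla F(q_j)|$ from below, and restrict the unknowns to a compact set. Countably many such choices suffice, and each defines a closed set of functions. Trigonometric polynomials in $\mathcal F$ of sufficiently high degree can prescribe the 5-jets at these points arbitrarily. In any translate of this space of polynomials, the functions satisfying all the conditions therefore form a projection of a countable union of manifolds of smaller dimension. This set has measure zero, and the lemma is proved.

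**Lemma 3.** *Let $F$ satisfy Lemma 2. If there is a carrier of genus $g$, then there are at least $2g-56$ essential saddles.*

Proof. The carrier $U$ is the interior of a compact surface. Collapse each boundary circle to a point, and let $s_j$ be the number of infinite separatrices entering $U$ from the $j$-th circle. The Euler–Poincaré formula gives
$$4g-4=\sum_j(s_j-2).$$

Call the tangencies described in (ii) and (iii) exceptional. There are at most $18$ of them, with at most $108$ separatrices in total.

A boundary circle containing a nonexceptional tangency contains no other tangency. If this tangency is a saddle with a loop, then $s_j\le2$. If it is a saddle without loops, then $s_j=4$ and a punctured neighborhood of it lies in $U$, so it is essential. Hence $4g-4\le 2K+108$, where $K$ is the number of essential saddles. This proves the lemma.

## Section 3. Obstacles, Streets and Contours

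**The local data.** Fix a triple $(H_0,c_0,F_0)$ with nonsingular level and with tangencies as in Lemma 2(i). Select $k$ classes of saddles. Make the following choices, symmetrically in the even case.

- For each selected saddle $p$, take an open ball $W'_p$ of radius less than $1/2$ containing $p$. The closures of these balls are to be disjoint and to contain no other tangency.
- Take a sufficiently small closed ball $W_p\subset W'_p$ centered at $p$. Fix lifts of the balls to $\mathbb R^3$.
- For the $i$-th class, take a function $\psi_i\in\mathcal F$ supported inside the balls $W_p$ of this class and equal to $1$ near their centers.

Let $(H,c,F)$ range over a small neighborhood $\mathcal N$ of the given triple. For small $t\in\mathbb R^k$ put
$$F_t=F+\sum_i t_i\psi_i,\qquad M_t=\{F_t=c\}.$$
The surface $M_t$ is nonsingular and does not depend on $t$ outside the balls $W_p$. Its only tangency in $W'_p$ is a saddle $p_t$.

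Let $\sigma_p$ be the sign of $\langle\nabla F,H\rangle$ at this saddle. The **signed height**
$$v_i=\sigma_p\,z(p_t)$$
is the same for all $p$ in the $i$-th class. It depends on $t$ only through $t_i$, and its derivative is $-1/|\langle\nabla F,H\rangle|$. So $t\mapsto v$ is uniformly bi-Lipschitz, and we may use $v$ as the parameter. Choose a small cube $I$ of values of $t$, centered at zero, whose image lies in a cube $Q_0$ of admissible values of $v$. The side of $Q_0$ can be taken the same throughout $\mathcal N$.

Consider a plane $z=h$ and a lifted ball $W_p+m$ of class $i$. Its **label** is
$$\ell=\sigma_p\bigl(h-\langle H,m\rangle\bigr).$$
The plane passes through the saddle in this ball exactly when $\ell=v_i$. If $\mathcal N$ and $Q_0$ are small enough, we have two properties.

**Property 1.** Suppose $\ell$ lies in the $i$-th side of $Q_0$. Then the plane cuts the ball in a disc, and the section meets the boundary of this disc in four points independent of $v$. They divide the boundary into four arcs, the **corners**, on which $F_t-c$ is alternately positive and negative. For $v_i>\ell$ the section in the disc consists of two arcs cutting off the positive corners. For $v_i<\ell$ it consists of two arcs cutting off the negative corners.

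This is the Morse lemma with parameters: the critical value of $F_t-c$ on the disc has the sign of $\ell-v_i$.

**Property 2.** If $v_i$ varies without passing through $\ell$, the section inside the ball changes by an isotopy fixed near the boundary sphere.

Indeed, the section stays nonsingular in the ball, and $\psi_i$ vanishes near the sphere.

Denote by $\Phi(v)$, or $\Phi(t)$, **the measure of the closed trajectories of $M_t$ that meet at least one ball $W_p$.**

**The streets.** Fix $(H,c,F)\in\mathcal N$ and a cube $Q=Q_1\times\dots\times Q_k\subset Q_0$ of side $s$. In a given plane, the disc cut out of a ball of class $i$ is called an **obstacle** if its label lies in $Q_i$. The arcs of the section outside the obstacles are the **streets**. By Property 2, they join the same points for all $v\in Q$. Changing $v$ only changes their gluing inside the obstacles.

Let $v^+$ and $v^-$ be the vertices of $Q$ with all coordinates maximal and all coordinates minimal. A **positive contour** is a closed trajectory for $v^+$ passing through at least one obstacle. A **negative contour** is such a trajectory for $v^-$. Thus a contour is a closed chain of streets and corners, with all its corners of the same sign.

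Let $\mu$ be the measure $|dz|$ on the set of contours of both signs, modulo translations. Modulo translations, the corners form $4\nu k$ intervals of length $s$, parametrized by the label. A closed trajectory projects injectively to $T^3$, and each label equals $\pm z+\text{const}$. Hence, for every measurable $f\ge0$ on the corners,
$$\int\ \sum_{a\in\gamma}f(a)\;d\mu(\gamma)=\int_{\{\text{corners lying on contours}\}}f\,d\ell. \tag{1}$$

**Lemma 4.** *The total measure of the contours is at least $\nu ks$.*

Proof. Choose $y$ uniformly in the unit cube. Let $D$ be the open disc of radius $R$ centered at $y$ in the plane $z=z(y)$. Almost surely this plane contains no tangency of the surface corresponding to the center of $Q$, which we use to draw the streets.

Let $V$ be the number of obstacles contained in $D$. Let $B$ be the number of obstacles meeting $\partial D$ plus the number of points of the section on $\partial D$. Unfolding the sum over $\mathbb Z^3$ into an integral over $\mathbb R^3$ gives
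$$\mathbb E V=\pi R^2\nu ks+O(R),\qquad \mathbb E B=O(R).$$
For the points on $\partial D$ we used that the mean number of intersections of a translated curve with the periodic surface is at most the length of the curve times the area of the surface in $T^3$.

Form a plane graph. Its vertices are the obstacles contained in $D$, and its edges are the streets that join them inside $D$. Each vertex has four street ends. If an end does not belong to an edge, its street reaches $\partial D$ or an obstacle meeting $\partial D$. There are at most $4B$ such ends, and they all point into the unbounded face. So the number of edges satisfies $E\ge2V-2B$. By Euler's formula the graph has at least
$$E-V\ge V-2B$$
bounded faces.

No omitted end points into a bounded face. Therefore a boundary walk of such a face turns through exactly one corner at each obstacle it visits. The sign of $F_t-c$ on a given side of a street is constant, so all these corners have the same sign. The walk is thus a contour. Different faces use different corners and give different contours.

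Put $f(a)=1/n$ if the corner $a$ lies on a contour with $n$ corners, and $f(a)=0$ otherwise. The number of contours just found is at most the sum of $f$ over the corners in $D$. By unfolding and (1), the mean of this sum is at most $\pi R^2$ times the total mass of $\mu$. Divide by $\pi R^2$ and let $R\to\infty$. The lemma is proved.

## Section 4. Gluing the Streets at Random

We say that a positive contour is **realized** at $v\in Q$ if $v_i>\ell$ at each of its corners, where $i$ and $\ell$ are the class and label of the corner. For a negative contour we require $v_i<\ell$.

By Properties 1 and 2, a realized contour gives a closed trajectory for the parameter $v$. This trajectory lies in the same plane and cuts off the same corners. Different contours give different trajectories. So if $\Phi_Q(v)$ denotes the measure of the realized contours, then
$$\Phi(v)\ge\Phi_Q(v). \tag{2}$$

**Lemma 5.** *A change of one coordinate of $v$ by $\eta$ changes $\Phi_Q$ by at most $2\nu\eta$. The mean of $\Phi_Q$ over $Q$ is at least $e^{-4}\nu ks$.*

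Proof. Increase $v_i$ by $\eta$. We can only gain positive contours and lose negative ones. Each affected contour has a corner of class $i$ whose label lies in the interval traversed by $v_i$. Such corners of either sign have measure $2\nu\eta$. By (1), the gain and the loss both lie between $0$ and $2\nu\eta$.

For a corner $a$ of class $i$, let $w(a)$ be the proportion of $Q_i$ on which this corner is cut off. On each interval of corners, $w$ is uniformly distributed in $(0,1)$. The integral of $-\log w$ over all corners is therefore $4\nu ks$.

Take $v$ uniformly in $Q$. For a given contour, the conditions from different classes are independent, and those from the same class are nested. So the contour is realized with probability at least $\prod_{a\in\gamma}w(a)$. Let $L$ be the total mass of $\mu$. Jensen's inequality and (1) give
$$\mathbb E\,\Phi_Q\ \ge\ \int\prod_{a\in\gamma}w(a)\,d\mu(\gamma)\ \ge\ L\exp\Bigl(-\frac{4\nu ks}{L}\Bigr).$$
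The right side increases with $L$, and $L\ge\nu ks$ by Lemma 4. This proves the lemma.

From now on put
$$\delta=1.6\cdot10^{-5}.$$

**Lemma 6.** *For small $\varepsilon$, the set $\{t\in I:\Phi(t)\le\varepsilon\}$ can be covered by $C\varepsilon^{-(1-\delta)k}$ cubes of side $\varepsilon$. The constant $C$ is uniform over $\mathcal N$.*

Proof. We use McDiarmid's inequality [McD]. If a function $f$ of $k$ independent variables changes by at most $b$ when any one variable is changed, then
$$\mathbb P(f\le\mathbb Ef-\tau)\le\exp\bigl(-2\tau^2/(kb^2)\bigr).$$

Divide a cube $Q\subset Q_0$ of side $s$ into $1000^k$ equal cubes. Suppose one of them contains a point with $\Phi\le0.001\,\nu ks$. By (2) and Lemma 5, we have $\Phi_Q\le0.003\,\nu ks$ on the whole of this small cube. The mean of $\Phi_Q$ over $Q$ exceeds $0.018\,\nu ks$. Apply the inequality with $b=2\nu s$ and $\tau=0.015\,\nu ks$. The proportion of such small cubes is at most
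$$\exp\bigl(-1.125\cdot10^{-4}\,k\bigr)\le1000^{-\delta k}.$$

Start with $Q_0$ and subdivide repeatedly, keeping only the cubes that meet $\{\Phi\le\varepsilon\}$. As long as $\varepsilon\le0.001\,\nu ks$, each retained cube of side $s$ has at most $1000^{(1-\delta)k}$ retained subcubes. The process stops at a side comparable to $\varepsilon$. Returning from $v$ to $t$ changes only the constant. The lemma is proved.

## Section 5. All Directions and All Levels

The saving in Lemma 6 is proportional to $k$. We now show that varying $H$ and $c$ costs an amount independent of $k$.

**Lemma 7.** *If $\mathcal N$ and $I$ are small enough, there is $a>0$ with the following property for all small $\varepsilon$. Suppose that $\Phi(t)>\varepsilon$ for $(H,c,F)\in\mathcal N$ and $t\in I$, and that*
$$|H'-H|\le a\varepsilon^2,\qquad |c'-c|\le a\varepsilon.$$
*Then the surface $\{F_t=c'\}$ has a closed trajectory for the direction $H'$ that meets one of the balls $W'_p$.*

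Proof. Under a small perturbation, a tangency of one of the types in Lemma 2(i) splits into at most four tangencies from the same list [AGV]. So the numbers of tangencies and separatrices are uniformly bounded. Each end of a maximal annulus of closed trajectories is an extremum or adjoins a sector at a tangency, and different ends use different sectors. The number of these annuli is therefore bounded by a constant $N$.

In one of the annuli, the trajectories meeting the balls have measure greater than $\varepsilon/N$. Put $\eta=\varepsilon/(3N)$. One of these trajectories, $\gamma$, has height at distance at least $\eta$ from both ends of the annulus. Choose a point $q\in\gamma\cap W_p$ and lift the annulus to $\mathbb R^3$.

By the coarea formula, the integral over heights of the lengths of the trajectories in the annulus is at most the area of $M_t$. Hence there are trajectories $\gamma_+$ above $\gamma$ and $\gamma_-$ below it, of length $O(1/\varepsilon)$, whose heights differ from that of $\gamma$ by between $\eta/2$ and $\eta$. Let $A$ be the compact annulus between them.

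Follow the gradient line of $z|_{M_t}$ from $q$ up to $\gamma_+$ and down to $\gamma_-$. In $W'_p$ the gradient has norm at least a constant times $|z-z(p_t)|^{1/2}$. So this arc $\beta\subset A$ has length $O(\sqrt\varepsilon)$ and stays well inside $W'_p$.

Every point of $A$ can be joined to $\partial A$ within $A$ by a path no longer than the diameter of its component of $M_t$. Thus $A$ has diameter $O(1/\varepsilon)$ in $\mathbb R^3$.

Move $A$ to the level $c'$ along the gradient of $F_t$. Each point moves by $O(a\varepsilon)$. On the moved annulus, the function $\langle H',\,\cdot-q\rangle$ differs from the old height above $q$ by $O(a\varepsilon)$. For small $a$, it is greater than $\eta/4$ on one boundary curve and less than $-\eta/4$ on the other.

Take a regular value between these two numbers. Its level set in the annulus misses the boundary, so it consists of closed trajectories. One of them crosses the moved arc $\beta$, which still lies in $W'_p$. This proves the lemma.

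We may take $\mathcal N=\mathcal N_1\times\mathcal N_2$, where $\mathcal N_1$ is a compact neighborhood of $(H_0,c_0)$ and $\mathcal N_2$ is a closed neighborhood of $F_0$.

**Theorem 2.** *Fix $F\in\mathcal N_2$. Consider the set of $t\in I$ for which there exists $(H,c)\in\mathcal N_1$ such that no closed trajectory meets any ball $W'_p$. This set has upper box dimension at most*
$$k-\delta k+5.$$

Proof. Choose $O(\varepsilon^{-5})$ points of $\mathcal N_1$ that approximate every direction within $a\varepsilon^2$ and every level within $a\varepsilon$. If $t$ belongs to the set in question, Lemma 7 shows that $\Phi(t)\le\varepsilon$ at one of these points. By Lemma 6, the set is covered by $O(\varepsilon^{-5-(1-\delta)k})$ cubes of side $\varepsilon$. The theorem is proved.

Together with Lemma 3, this answers the second part of our Question: the codimension is bounded below by a linear function of the genus.

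**Proof of Theorem 1.** Put $k=4\cdot10^5$, so that $\delta k=6.4>5$. Discard the negligible set of Lemma 2. Suppose a remaining function $F_0$ has at least $8\cdot10^5$ essential saddles for some $H_0$ and nonsingular $c_0$. Select $k$ classes of them. Since they are essential, we can choose the balls $W'_p$ so that no closed trajectory meets them. We take these balls from a fixed countable family, for example those with rational centers and radii.

Construct $\mathcal N$ as above. Let $Y$ be the set of $F\in\mathcal N_2$ for which there is $(H,c)\in\mathcal N_1$ such that no closed trajectory meets any $W'_p$. A closed trajectory meeting an open ball persists under small perturbations, and $\mathcal N_1$ is compact. So $Y$ is closed.

Apply Theorem 2 at each point of $Y$. It shows that $Y$ meets every translate of $\operatorname{span}(\psi_1,\dots,\psi_k)$ in a set of measure zero. Hence $Y$ is negligible.

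There are countably many collections of balls. For each collection, the triples $(H_0,c_0,F_0)$ to which it applies form a separable metrizable space, so countably many of the neighborhoods $\mathcal N$ cover them. All the functions $F_0$ under consideration thus lie in a countable union of sets $Y$, which is negligible.

For every other function there are fewer than $8\cdot10^5$ essential saddles in each direction and on each nonsingular level. Lemma 3 then gives $g<4\cdot10^5+28$ for every carrier. The theorem is proved.

**Conclusion.** For a generic dispersion law, even or not, the carriers of chaotic trajectories have universally bounded genus. The bound does not depend on the Fermi surface, the energy or the magnetic field.

Our constants are certainly far from the best ones.

**Problem.** What is the largest genus of a carrier that survives for generic dispersion laws? Is it greater than three?
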